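\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\ov}{\overline}
\newcommand{\weakly}{\rightharpoonup}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[A variational approach to compressible Navier-Stokes]{A variational approach to compressible Navier-Stokes with density-dependent viscosity}
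\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q30, 76N10, 35A15}
\keywords{Compressible Navier-Stokes system, density-dependent viscosity, variational method, weak solutions}

\begin{abstract}
We show that minimizers of the Weighted Inertia-Dissipation-Energy (WIDE) functional of a compressible Newtonian fluid converge, along subsequences, to a global weak solution of the barotropic Navier-Stokes system. The result holds in bounded domains of dimension $d=2,3$, for all adiabatic exponents $\gamma>d/2$ and all finite-energy data. The functional is minimized under a bound on the velocity gradient which disappears in the limit. Shear and bulk viscosity may be unrelated, regular, bounded functions of the density, with the shear viscosity bounded away from zero. For a nonconstant shear viscosity of this kind, the existence of large-data weak solutions is itself new.
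\end{abstract}

\maketitle

\tableofcontents

%--------------------------------------------------------------------------
\section{Introduction}\label{sec:intro}
%--------------------------------------------------------------------------

The subject of this paper is the barotropic Navier-Stokes system
\begin{equation}\label{eq:NS}
\begin{split}
 &\partial_t\rho+\div(\rho u)=0,\\
 &\partial_t(\rho u)+\div(\rho u\otimes u)+\nabla\rho^\gamma=\div\big(\A(\rho)\nabla u\big)
\end{split}
\end{equation}
for the density $\rho\ge0$ and the velocity $u$ of a compressible fluid which fills a bounded domain $\Omega\subset\R^d$, $d=2,3$, and adheres to its boundary. The viscous stress is Newtonian,
\[
 \A(\rho)M=2\mu(\rho)M^\circ+\lambda(\rho)(\tr M)I,\qquad M^\circ=\tfrac12(M+M^\top)-\tfrac1d(\tr M)I,
\]
and both the shear viscosity $\mu$ and the bulk viscosity $\lambda$ depend on the density. We construct global weak solutions by minimizing the {\it Weighted Inertia-Dissipation-Energy} (WIDE) functionals
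\begin{equation}\label{eq:I}
 I^\eps(\varphi)=\int_0^\infty\!\!\int_\Omega\frac{\e^{-t/\eps}}{\eps}\left\{\frac{\eps^2}{2}\rho|a|^2+\frac\eps2\A(\rho)\nabla u:\nabla u+\frac{\rho^\gamma}{\gamma-1}\right\}dx\,dt .
\end{equation}
Here $\varphi$ is a motion of the fluid, and $\rho$, $u$, and $a=\partial_tu+u\cdot\nabla u$ are its density, velocity, and acceleration. Competitors satisfy initial and boundary conditions and the bound $|\nabla u|\le\eps^{-\alpha}$, where $\alpha\in(0,1)$ is arbitrary.

Write $S=\A(\rho)\nabla u$ and $D^*f=\partial_tf+\div(f\otimes u)$. If the bound is disregarded, a critical point formally solves
\begin{equation}\label{eq:ELformal}
 (1-\eps D^*)^2(\rho a)-(1-\eps D^*)\div S+\nabla\rho^\gamma=\eps\div W,
\end{equation}
with $W$ quadratic in $\nabla u$. For $\eps=0$ this is the momentum balance in \eqref{eq:NS}. We establish the following.

\vspace{3mm}
\begin{center}
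\begin{minipage}{0.82\linewidth}
Let $\gamma>d/2$ and let $\mu\ge\mu_0>0$ and $\lambda\ge0$ be bounded and regular. Then $I^\eps$ has minimizers for small $\eps$ (Proposition \ref{prop:min}). Along subsequences, their densities and velocities converge to a finite-energy weak solution of \eqref{eq:NS} (Theorem \ref{thm:main}).
\end{minipage}
\end{center}
\vspace{3mm}

Exponentially weighted functionals were used by {\sc Ilmanen} \cite{Ilmanen} for mean-curvature flow and by {\sc Mielke \& Ortiz} \cite{MO} for rate-independent systems. {\sc De Giorgi} \cite{DG} conjectured that they produce solutions of nonlinear wave equations. Up to subsequences, this was proved by {\sc Stefanelli} \cite{Ste11} on finite time intervals and by {\sc Serra \& Tilli} \cite{ST12,ST16} on the half-line. For fluids, the Lagrangian form of \eqref{eq:I} with constant viscosities was derived by {\sc Ortiz, Schmidt, \& Stefanelli} \cite{OSS}. They then specialized it to incompressible flow, added a stabilizing term, and obtained Leray-Hopf solutions. Incompressible non-Newtonian fluids were treated by {\sc Bathory \& Stefanelli} \cite{BS} and {\sc Lienstromberg, Schiffer, \& Schubert} \cite{LSS}. We know of no earlier convergence result for the compressible functional. A variational scheme of a different, time-discrete type was applied to compressible fluids by {\sc Breit, Kampschulte, \& Schwarzacher} \cite{BKS}.

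The survey \cite{Ste24} observes that most problems solved by the WIDE method are accessible by other methods as well. For \eqref{eq:NS} the situation is different. If $\mu$ and $\lambda$ are constant, large-data weak solutions are due to {\sc Lions} \cite{Lions} and, for all $\gamma>d/2$, to {\sc Feireisl, Novotn\'y, \& Petzeltov\'a} \cite{FNP}. Still for constant viscosities, {\sc Hong, Peng, \& Zhu} \cite{HPZ} recently reached $\gamma>4/3$ on the three-dimensional torus, see also \cite{LZ}. This theory rests on the weak continuity of the effective viscous flux, whose proof commutes $\mu$ with Riesz transforms. The commutator can be handled if $\mu$ depends on the temperature, which has a gradient, as shown by {\sc Feireisl} \cite{Fe04}. The density has no such regularity. The quantitative method of {\sc Bresch \& Jabin} \cite{BJ} covers nonmonotone pressures and mildly anisotropic stresses, with viscosities independent of $\rho$.

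The large-data results for density-dependent viscosities require special structure. {\sc Vaigant \& Kazhikhov} \cite{VK} treat $d=2$ with constant $\mu$ and rapidly growing $\lambda$. {\sc Bresch \& Desjardins} \cite{BD} found an estimate on the density gradient when
\[
 \lambda(\rho)=2\rho\mu'(\rho)-2(1-1/d)\mu(\rho).
\]
It underlies the existence theorems of {\sc Vasseur \& Yu} \cite{VY}, {\sc Li \& Xin} \cite{LX}, and {\sc Bresch, Vasseur, \& Yu} \cite{BVY}. Together with $\lambda\ge0$, this relation forces $\mu(0)=0$. For nondegenerate $\mu(\rho)$, {\sc Zodji} \cite{Zodji} constructed planar solutions with piecewise H\"older density under smallness assumptions. To the best of our knowledge, Theorem \ref{thm:main} is the first existence result in several dimensions for arbitrary finite-energy data and a shear viscosity which depends on the density and is bounded above and below.

%--------------------------------------------------------------------------
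\section{The WIDE functional of a compressible fluid}\label{sec:WIDE}
%--------------------------------------------------------------------------

A {\it motion} is a family of bi-Lipschitz homeomorphisms $\varphi(t)$ of $\Omega$ with $\varphi(0)={\rm id}$. Let $F=\nabla\varphi$ and $J=\det F$, and let $\rho_0$ be the initial density. The Eulerian fields of the motion are given by
\begin{equation}\label{eq:fields}
 \rho\circ\varphi=\rho_0/J,\qquad u\circ\varphi=\dot\varphi,\qquad a\circ\varphi=\ddot\varphi .
\end{equation}
The continuity equation then holds automatically. The momentum balance takes the form $\rho_0\ddot\varphi+\partial_{\dot\varphi}\Psi+\partial_\varphi E=0$, with
\[
 \Psi=\frac12\int_\Omega\A(\rho_0/J)(\dot FF^{-1}):\dot FF^{-1}\,J\,dy,\qquad
 E=\int_\Omega\frac{\rho_0^\gamma J^{1-\gamma}}{\gamma-1}\,dy .
\]
Following \cite[Sec.~2]{OSS}, one associates with such a balance the weighted integral of $\frac{\eps^2}2\int_\Omega\rho_0|\ddot\varphi|^2dy+\eps\Psi+E$. A change of variables gives \eqref{eq:I}.

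We add no term to this functional. The role of the stabilization in \cite{OSS} is played by the bound $|\nabla u|\le\eps^{-\alpha}$. It ensures that the flow is bi-Lipschitz, and it says that the fluid deforms little during a time of order $\eps$. The passage to the limit has three parts.

First, we vary the motion and slow it down at the same time, so that the bound is preserved. Time reparametrizations and the resulting averaged energy come from \cite{ST12,ST16}. Here they also control the reaction to the constraint. After averaging along particle paths, \eqref{eq:ELformal} becomes the momentum balance with an error stress which is small in $L^1$. We improve on $L^1$ by combining the weak-type estimate for singular integrals with the sign of the pressure, a device due to {\sc Allard} \cite{Allard}, see also \cite{DPR}.

The second part replaces the effective viscous flux and is the main new point. We regard bounded sequences in $L^2$ as elements of a Hilbert space and consider the orthogonal projection $P$ onto those which vary slowly along particle paths. Multiplication by $\mu(\rho^\eps)$ does not commute with Riesz transforms, but both commute with $P$. Hence the slow part of the velocity gradient is still a gradient, and the slow part of the stress is still given by Newton's law. The commutator argument of \cite{Lions}, applied to all slow tensor fields, then shows that the oscillations of these two parts are orthogonal.

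Finally, this orthogonality bounds the growth of the defect of the internal energy, in the spirit of {\sc Bresch \& Burtea} \cite{BB}. The variable viscosity contributes a term of the wrong sign, proportional to $|\nabla u|^2$ times the defect. We remove it by a Gronwall argument along the flow, as is done for other defects in \cite{LM,BJ}.

%--------------------------------------------------------------------------
\section{Statement of the main result}\label{sec:main}
%--------------------------------------------------------------------------

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain, let $\gamma>d/2$, and set $\beta=2\gamma/(\gamma+1)$. We assume that $\mu,\lambda\in C^2([0,\infty))$ satisfy
\begin{equation}\label{eq:visc}
 \mu\ge\mu_0>0,\qquad\lambda\ge0,\qquad\sup_{r\ge0}\big(|\A(r)|+(1+r)|\A'(r)|+r^2|\A''(r)|\big)<\infty .
\end{equation}
The last condition holds, for instance, whenever $\mu$ and $\lambda$ are constant for large densities. Their oscillation need not be small.

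The data are $0\le\rho_0\in L^\gamma(\Omega)$ and a measurable $u_0$ with
\[
 \mathcal E_0:=\int_\Omega\Big(\frac12\rho_0|u_0|^2+\frac{\rho_0^\gamma}{\gamma-1}\Big)dx<\infty .
\]
Densities and velocities are extended by zero outside $\Omega$, and motions by the identity.

\begin{definition}[Finite-energy weak solutions]
A pair $(\rho,u)$ with $\rho\ge0$ and $u\in L^2(0,\infty;H^1_0(\Omega))$ is a \emph{finite-energy weak solution} of \eqref{eq:NS} if the following hold.
\begin{itemize}
\item[(i)] $\rho$ and $\rho u$ are weakly continuous on $[0,\infty)$ with values in $L^\gamma$ and $L^\beta$, and equal $\rho_0$ and $\rho_0u_0$ at $t=0$.
\item[(ii)] In the sense of distributions, the momentum equation holds in $(0,\infty)\times\Omega$, and the continuity equation holds in $(0,\infty)\times\R^d$ together with
\begin{equation}\label{eq:ren}
 \partial_tb(\rho)+\div(b(\rho)u)+b^\sharp(\rho)\div u=0,\qquad b^\sharp(r):=rb'(r)-b(r),
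\end{equation}
for all $b\in C^1([0,\infty))$ which are constant for large $r$.
\item[(iii)] For a.e.\ $t>0$,
\begin{equation}\label{eq:ei}
 \int_\Omega\Big(\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1}\Big)(t)\,dx+\int_0^t\!\!\int_\Omega\A(\rho)\nabla u:\nabla u\,dx\,ds\le\mathcal E_0 .
\end{equation}
\end{itemize}
\end{definition}

Fix $\alpha\in(0,1)$ and put
\[
 L=\eps^{-\alpha},\qquad\tau=\eps^{(1+\alpha)/2},\qquad\text{so that}\quad\tau L=\eps/\tau\to0\quad\text{as }\eps\to0 .
\]
By truncation and by the density of $C_c^\infty(\Omega)$ in $L^2(\rho_0\,dx)$, we can choose $\rho_0^\eps\in L^\infty(\Omega)$ with $\inf_\Omega\rho_0^\eps>0$ and $u_0^\eps\in C_c^\infty(\Omega;\R^d)$ such that
\[
 \rho_0^\eps\to\rho_0\ \text{in }L^\gamma,\qquad\sqrt{\rho_0^\eps}\,u_0^\eps\to\sqrt{\rho_0}\,u_0\ \text{in }L^2,\qquad|\nabla u_0^\eps|\le\eps^{-\alpha/2}.
\]
The set $U^\eps$ of admissible motions consists of the flows $\varphi$ of fields $u\in L^\infty(0,\infty;W^{1,\infty}(\R^d;\R^d))$, vanishing outside $\Omega$, such that
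\[
 |\nabla u|\le L\ \text{a.e.},\qquad\varphi\in H^2_{\rm loc}([0,\infty);L^2(\Omega)),\qquad\dot\varphi(0)=u_0^\eps .
\]
The functional $I^\eps:U^\eps\to[0,\infty]$ is defined by \eqref{eq:I} and \eqref{eq:fields}, with $\rho_0^\eps$ in place of $\rho_0$.

\begin{theorem}[Variational approach to compressible Navier-Stokes]\label{thm:main}
Under the above assumptions, $I^\eps$ has a minimizer in $U^\eps$ for all sufficiently small $\eps$. Let $\rho^\eps$ and $u^\eps$ be the density and the velocity of any minimizer. Every sequence $\eps\to0$ has a subsequence along which
\[
 \rho^\eps\to\rho\quad\text{in }L^1((0,T)\times\Omega)\ \text{for all }T>0,\qquad
 u^\eps\weakly u\quad\text{in }L^2(0,\infty;H^1_0(\Omega)),
\]
where $(\rho,u)$ is a finite-energy weak solution of \eqref{eq:NS}. In particular, such a solution exists globally in time for all data of finite energy.
\end{theorem}

Minimizers are constructed in Section \ref{sec:min}. Sections \ref{sec:EL} and \ref{sec:bounds} turn minimality into an approximate momentum balance. Section \ref{sec:flux} analyzes the oscillations of the stress, and Section \ref{sec:conv} completes the proof. We do not know whether the bound on $\nabla u$ can be dropped from $U^\eps$. Unbounded or degenerate shear viscosities and exponents $\gamma\le d/2$ are not covered.

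We close this section with notation and some standard tools. We regard $\ov\Omega$ as a subset of a large flat torus $\T$. On $\T$, the symbol $(f)_\T$ denotes the mean of $f$, the function $\Delta^{-1}f$ is the mean-free solution of $\Delta g=f-(f)_\T$, and $R_{ij}=\partial_i\partial_j\Delta^{-1}$. The operators $R_{ij}$ are bounded on $L^q$ for $1<q<\infty$ and are of weak type $(1,1)$. For $2<q<\infty$ let $1/q_*=1/2+1/q$. The commutator theorem of Calder\'on and Coifman-Meyer \cite{Calderon,CM} gives
\begin{equation}\label{eq:comm}
 \big\|\nabla\big(v\,R_{ij}f-R_{ij}(vf)\big)\big\|_{L^{q_*}(\T)}\le C\|v\|_{H^1(\T)}\|f\|_{L^q(\T)} .
\end{equation}

For $u\in L^2_tH^1_x$ we write $D_uf=\partial_tf+\div(fu)-f\div u$. The commutator lemma of DiPerna and Lions \cite{DL} yields the chain rule
\begin{equation}\label{eq:chain}
 D_u\Theta(f_1,f_2)=\partial_1\Theta(f_1,f_2)\,D_uf_1+\partial_2\Theta(f_1,f_2)\,D_uf_2
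\end{equation}
for $\Theta\in C^1$ and bounded $f_i$ with $D_uf_i\in L^1$. If $u$ is Lipschitz in space with flow $\varphi$, then $(D_uf)\circ\varphi=\partial_t(f\circ\varphi)$.

For $v\in H^1(\T;\R^d)$ and measurable $\rho\ge0$, integration by parts gives Korn's inequality
\begin{equation}\label{eq:korn}
 \int_\T\A(\rho)\nabla v:\nabla v\,dx\ge2\mu_0\int_\T|(\nabla v)^\circ|^2dx\ge\mu_0\int_\T|\nabla v|^2dx .
\end{equation}
If $|f|+(1+r)|f'|$ is bounded on $[0,\infty)$, then
\begin{equation}\label{eq:lip}
 |f(r)-f(r')|\le C\,\frac{|r-r'|}{1+r+r'},
\end{equation}
as one sees by distinguishing whether or not $(1+r)/(1+r')$ lies in $[1/2,2]$.

From now on $\eps$ is small. The constants $c,C>0$ do not depend on $\eps$, and $o(1)$ refers to $\eps\to0$. For $\varphi\in U^\eps$ we set $S=\A(\rho)\nabla u$ and $p=\rho^\gamma$, and we introduce the functions of time
\begin{gather*}
 K=\frac12\int_\Omega\rho_0^\eps|\dot\varphi|^2dy,\qquad N=\frac12\int_\Omega\rho_0^\eps|\ddot\varphi|^2dy,\qquad\Psi=\frac12\int_\Omega S:\nabla u\,dx,\\
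 E=\int_\Omega\frac{p}{\gamma-1}\,dx,\qquad\Lambda=\eps^2N+\eps\Psi+E .
\end{gather*}
With $\cM f(t)=\int_t^\infty\eps^{-1}\e^{-(s-t)/\eps}f(s)\,ds$ we have $I^\eps(\varphi)=\cM\Lambda(0)$.

%--------------------------------------------------------------------------
\section{Existence of minimizers}\label{sec:min}
%--------------------------------------------------------------------------

The dissipation is not jointly convex in $(\rho,\nabla u)$. As for semiconvex energies \cite{MS}, the exponential weight makes up for this.

\begin{proposition}[Existence of minimizers]\label{prop:min}
For small $\eps$, the functional $I^\eps$ attains its minimum on $U^\eps$, and $\min I^\eps\le E(0)+o(1)$.
\end{proposition}

\begin{proof}
Consider $\varphi(t,y)=y+\sqrt\eps\,(1-\e^{-t/\sqrt\eps})u_0^\eps(y)$. We have $|\nabla\varphi-I|\le\eps^{(1-\alpha)/2}$ and $|\nabla u|\le2\eps^{-\alpha/2}\le L$, so $\varphi\in U^\eps$. Moreover, $\eps^2N\le C\eps$, $\eps\Psi\le C\eps^{1-\alpha}$, and $E\le E(0)+o(1)$ uniformly in time. This proves the upper bound.

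Now fix $\eps$ and let $\varphi_n$ be a minimizing sequence. Along a subsequence, $u_n\to u$ weakly$^*$ in $L^\infty_tW^{1,\infty}_x$, and $\varphi_n\to\varphi$ locally uniformly and weakly in $H^2(0,T;L^2(\Omega))$ for all $T$. Since the $u_n$ are equi-Lipschitz in space, $\varphi$ is the flow of $u$. Thus $\varphi\in U^\eps$. The densities $\rho_n$ are the push-forwards of $\rho_0^\eps$, and they are bounded above and below on $(0,T)\times\Omega$. Hence they converge weakly$^*$ to the density $\rho$ of $\varphi$. The terms involving $N$ and $E$ are lower semicontinuous by convexity, and it remains to treat $\Psi$.

Denote by a bar the weak$^*$ limits along a further subsequence, and put
\[
 w_n=\nabla u_n-\nabla u,\qquad\omega^2=\ov{|w_n|^2},\qquad z=\tfrac12\,\ov{\big(\sqrt{\rho_n/\rho}-1\big)^2}=1-\ov{\sqrt{\rho_n}}\big/\sqrt\rho .
\]
By \eqref{eq:visc} and \eqref{eq:lip},
\begin{align*}
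 |\A(r)-\A(\rho)|&\le C|\sqrt{r/\rho}-1|,\\
 |\A(r)-\A(\rho)-\A'(\rho)(r-\rho)|&\le C|\sqrt{r/\rho}-1|^2 .
\end{align*}
For the second bound, use Taylor's formula if $1/2\le r/\rho\le2$, and otherwise bound the left-hand side by $C(1+r/\rho)$. Expanding $\nabla u_n=\nabla u+w_n$ and using $\ov{w_n}=0$, $\ov{\rho_n}=\rho$, and $|\nabla u|\le L$, we get
\[
 \ov{\A(\rho_n)\nabla u_n:\nabla u_n}-\A(\rho)\nabla u:\nabla u\ge\ov{\A(\rho_n)w_n:w_n}-CL\sqrt z\,\omega-CL^2z .
\]
Together with \eqref{eq:korn}, this gives
\begin{equation}\label{eq:lsc}
 \lim_{n\to\infty}\int_0^\infty\e^{-t/\eps}\,2(\Psi_n-\Psi)\,dt\ge\int_0^\infty\!\!\int_\Omega\e^{-t/\eps}\Big(\frac{\mu_0}2\omega^2-CL^2z\Big)dx\,dt .
\end{equation}

To estimate $z$, we pass to the limit in
\[
 \partial_t\sqrt{\rho_n}+\div(\sqrt{\rho_n}\,u_n)=\tfrac12\sqrt{\rho_n}\div u_n .
\]
This is possible since the equation makes $\sqrt{\rho_n}$ relatively compact in $C([0,T];H^{-1})$. Comparing the limit with $D_u\sqrt\rho=-\frac12\sqrt\rho\div u$ along the flow, we find
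\[
 D_uz=-\tfrac12\,\ov{\big(\sqrt{\rho_n/\rho}-1\big)\tr w_n},\qquad z(0)=0 .
\]
Therefore
\[
 \frac{d}{dt}\int_\Omega z\,dx\le C\int_\Omega(Lz+\sqrt z\,\omega)\,dx\le\int_\Omega\Big(\frac{z}{2\eps}+C\eps\omega^2\Big)dx,
\]
because $\eps L$ is small. We multiply by $\e^{-t/\eps}$ and integrate by parts. As $0\le z\le1$, the result is
\[
 \int_0^\infty\!\!\int_\Omega\e^{-t/\eps}z\,dx\,dt\le C\eps^2\int_0^\infty\!\!\int_\Omega\e^{-t/\eps}\omega^2\,dx\,dt .
\]
Hence the right-hand side of \eqref{eq:lsc} is nonnegative when $\eps L$ is small enough, and $\varphi$ is a minimizer.
\end{proof}

%--------------------------------------------------------------------------
\section{Euler-Lagrange inequalities}\label{sec:EL}
%--------------------------------------------------------------------------

In this section and the next, $\varphi$ is a minimizer and we omit the superscript $\eps$ from its fields. The map $X_{t,s}=\varphi(s)\circ\varphi(t)^{-1}$ takes the position of a particle at time $t$ to its position at time $s$. By Gronwall's lemma,
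\begin{equation}\label{eq:short}
 |\nabla X_{t,s}-I|+\Big|\frac{\rho(s)\circ X_{t,s}}{\rho(t)}-1\Big|\le C\tau L\quad\text{in }\Omega,\qquad\text{if }|s-t|\le2\tau .
\end{equation}
Define
\[
 Z=\cM\Lambda+K-\eps K',\qquad\Gamma=4\eps N+2\Psi,
\]
and write $\tilde k=k+2\eps k'+\eps^2k''$ for a smooth function $k$ of time.

\begin{lemma}[Euler-Lagrange inequalities]\label{lem:EL}
The distribution $m=-Z'-\Gamma$ is a nonnegative Radon measure on $(0,\infty)$. Moreover, there is a tensor field $W$ with $|W|\le C|\nabla u|^2$ such that the following holds. Let $t\ge0$, $k\in C_c^\infty(t,t+2\tau)$, $\zeta\in C_c^\infty(\Omega;\R^d)$, and $\zeta_s=\zeta\circ X_{s,t}$. Then
\begin{equation}\label{eq:EL}
\begin{split}
 &\Big|\int_0^\infty\!\!\int_\Omega\tilde k\,\rho a\cdot\zeta_s+\big((k+\eps k')S-kpI+\eps kW\big):\nabla\zeta_s\,dx\,ds\Big|\\
 &\qquad\le\frac CL\,\|\nabla\zeta\|_{L^\infty}\int(|k|+\eps|k'|)\,dm .
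\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell(s)=\e^{s/\eps}k(s)$. For small $\delta>0$ put
\[
 \varphi_\delta(s)=\varphi(s)+\delta\ell(s)\,\zeta\circ\varphi(t)=({\rm id}+\delta\ell\zeta_s)\circ\varphi(s).
\]
This is a motion with the same initial and boundary values as $\varphi$. Its velocity and density satisfy
\begin{equation}\label{eq:varied}
\begin{split}
 \nabla u_\delta\circ\varphi_\delta&=\big[(\nabla u+\delta\ell'\nabla\zeta_s)(I+\delta\ell\nabla\zeta_s)^{-1}\big]\circ\varphi,\\
 \rho_\delta\circ\varphi_\delta&=\big[\rho/\det(I+\delta\ell\nabla\zeta_s)\big]\circ\varphi .
\end{split}
\end{equation}
By \eqref{eq:short} and $\eps L\le1$, there is a constant $C_*$ such that, for small $\delta$,
\[
 |\nabla u_\delta(s)|\le L\big(1+\delta\e^{s/\eps}h_0(s)\big),\qquad h_0:=\frac{C_*}{\eps L}\|\nabla\zeta\|_{L^\infty}(|k|+\eps|k'|).
\]
Take $h\in C_c^\infty(0,\infty)$ with $h\ge h_0$, let $g(s)=\int_0^s\e^{\sigma/\eps}h(\sigma)\,d\sigma$, and define $\psi_\delta$ by
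\[
 \psi_\delta(s+\delta g(s))=\varphi_\delta(s).
\]
Its velocity at time $s+\delta g(s)$ is $u_\delta(s)/j(s)$, where $j=1+\delta g'$. Hence $\psi_\delta\in U^\eps$. Denoting by $\Psi_\delta$ and $E_\delta$ the functions associated with $\varphi_\delta$, we have
\[
 I^\eps(\psi_\delta)=\int_0^\infty\frac{\e^{-(s+\delta g)/\eps}}{\eps}\bigg\{\frac{\eps^2}2\int_\Omega\rho_0^\eps\Big|\frac{\ddot\varphi_\delta}{j^2}-\frac{\delta g''\dot\varphi_\delta}{j^3}\Big|^2dy+\frac{\eps\Psi_\delta}{j^2}+E_\delta\bigg\}\,j\,ds .
\]
Since $\ell$ and $g'$ have compact support, this expression is differentiable at $\delta=0$ by dominated convergence. By minimality the derivative is nonnegative.

The derivative is the sum of two contributions. By \eqref{eq:varied}, the one from $\varphi_\delta$ equals $\mathcal I/\eps$, where $\mathcal I$ is the integral on the left of \eqref{eq:EL} with
\[
 W=-(\nabla u)^\top S+\tfrac12\big((\A(\rho)-\rho\A'(\rho))\nabla u:\nabla u\big)I .
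\]
The one from the reparametrization is
\begin{align*}
 &\int_0^\infty\frac{\e^{-s/\eps}}\eps\Big\{\Big(g'-\frac g\eps\Big)\Lambda-\eps g'\Gamma-\eps^2g''K'\Big\}ds\\
 &\qquad=\int_0^\infty\Big\{h\,\frac{\Lambda-\cM\Lambda}{\eps}-h\Gamma-(h+\eps h')K'\Big\}ds=\langle m,h\rangle .
\end{align*}
Here we used Fubini's theorem and $\eps(\cM\Lambda)'=\cM\Lambda-\Lambda$. Thus $\mathcal I+\eps\langle m,h\rangle\ge0$. The choice $\zeta=0$ shows that $m\ge0$. Letting $h$ decrease to $h_0$ and using both $\zeta$ and $-\zeta$, we obtain \eqref{eq:EL}.
\end{proof}

%--------------------------------------------------------------------------
\section{A-priori estimates}\label{sec:bounds}
%--------------------------------------------------------------------------

The sign of $m$ gives the energy inequality, which in turn bounds $m$.

\begin{proposition}[Energy estimate]\label{prop:energy}
We have $\int_0^{2\eps}\Gamma\,dt=o(1)$ and, uniformly in $t\ge0$,
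\begin{equation}\label{eq:energy}
 K(t)+E(t)+\int_0^t\Gamma\,ds+m((\eps,t))\le\mathcal E_0+o(1),
\end{equation}
where $(\eps,t)$ is empty for $t\le\eps$. In particular,
\begin{equation}\label{eq:bounds}
 \|\rho\|_{L^\infty_tL^\gamma_x}+\|\sqrt\rho\,u\|_{L^\infty_tL^2_x}+\|u\|_{L^2_tH^1_x}+\sqrt\eps\,\|\sqrt\rho\,a\|_{L^2_tL^2_x}+m((\eps,\infty))\le C .
\end{equation}
\end{proposition}

\begin{proof}
From $E'=-\int_\Omega p\div u\,dx$ we get $|E'|\le CLE$, and so
\begin{equation}\label{eq:ME}
 E\le(1+C\eps L)\,\cM E .
\end{equation}
Comparison with Proposition \ref{prop:min} yields $\cM(\eps^2N+\eps\Psi)(0)=o(1)$, which implies the first assertion. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:layer}
 \int_0^{2\eps}\sqrt N\,dt=o(1).
\end{equation}
Thus $K=K(0)+o(1)$ and $E=E(0)+o(1)$ on $[0,\eps]$, and \eqref{eq:energy} holds on this interval. For $t\le\eps$ we also have
\[
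 \cM\Lambda(t)\le\e^{t/\eps}\Big(\cM\Lambda(0)-\int_0^t\eps^{-1}\e^{-s/\eps}E\,ds\Big)\le E(0)+o(1).
\]
It follows that
\[
 \frac1\eps\int_0^\eps Z\,dt=\frac1\eps\int_0^\eps(\cM\Lambda+K)\,dt-K(\eps)+K(0)\le\mathcal E_0+o(1).
\]
Since $Z'=-\Gamma-m$, for every $t\ge\eps$ and a.e.\ $s>t$ we obtain
\[
 Z(s)+\int_\eps^t\Gamma\,d\sigma+m((\eps,t))\le\mathcal E_0+o(1).
\]
We multiply by $\eps^{-1}\e^{-(s-t)/\eps}$ and integrate over $s>t$. For fixed $\eps$ the function $K$ is bounded, so $\cM(K-\eps K')=K$ and $\cM Z=K+\cM^2\Lambda$. Applying \eqref{eq:ME} twice gives \eqref{eq:energy}. Finally, \eqref{eq:bounds} follows from \eqref{eq:korn}.
\end{proof}

Next we average along particle paths. Fix $0\le\kappa_1\in C_c^\infty(1,2)$ with integral one, and let $\kappa=\tau^{-1}\kappa_1(\cdot/\tau)$. Then $\int\tilde\kappa=1$ and $\int|\tilde\kappa|\le C$. Define
\begin{align*}
 (\hat u,\hat a)(t)&=\int\tilde\kappa(s-t)\,(u,a)(s)\circ X_{t,s}\,ds,\\
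 \hat S(t)&=\int\kappa(s-t)\,S(s)\circ X_{t,s}\,ds .
\end{align*}
In Lagrangian variables these are convolutions in time. Therefore
\begin{equation}\label{eq:hatmom}
 \partial_t(\rho\hat u)+\div(\rho\hat u\otimes u)=\rho\hat a,
\end{equation}
and \eqref{eq:short} and \eqref{eq:bounds} give
\begin{equation}\label{eq:hatbounds}
\begin{gathered}
 \|\sqrt\rho\,\hat u\|_{L^\infty_tL^2_x}+\sqrt\eps\,\|\sqrt\rho\,\hat a\|_{L^2_tL^2_x}+\|\hat S\|_{L^2_tL^2_x}\le C,\\
 \|\sqrt\rho\,(\hat u-u)\|_{L^2_tL^2_x}\le C\tau\|\sqrt\rho\,a\|_{L^2_tL^2_x}\le C\eps^{\alpha/2}.
\end{gathered}
\end{equation}
From now on $T>0$ is arbitrary, $Q=(0,T)\times\T$, and constants may depend on $T$.

\begin{proposition}[Averaged momentum balance]\label{prop:avg}
Let $\eta=\min\{\alpha,(1-\alpha)/2\}$. There is a function $e\ge0$ with $\int_0^Te\,dt\le C\eps^\eta$ such that
\begin{equation}\label{eq:avg}
 \Big|\int_\Omega\big(\rho\hat a\cdot\zeta+(\hat S-pI):\nabla\zeta\big)(t)\,dx\Big|\le e(t)\|\nabla\zeta\|_{L^\infty}
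\end{equation}
for all $t\ge0$ and $\zeta\in C_c^\infty(\Omega;\R^d)$. Moreover, $\rho_0^\eps\hat u(0)\weakly\rho_0u_0$ in $L^\beta(\Omega)$.
\end{proposition}

\begin{proof}
Use \eqref{eq:EL} with $k=\kappa(\cdot-t)$ and change variables by $X_{t,s}$ in the integral at time $s$. The inertial term becomes exactly $\int_\Omega\rho\hat a\cdot\zeta\,dx$. By \eqref{eq:short}, the terms with $kS$ and $kp$ become the other two terms in \eqref{eq:avg}, up to an error bounded by
\[
 C\tau L\,\|\nabla\zeta\|_{L^\infty}\int k\,\big(\|S\|_{L^1}+\|p\|_{L^1}\big)\,ds .
\]
Since $|k|+\tau|k'|\le C/\tau$, we obtain \eqref{eq:avg} with
\[
 e(t)=\frac C\tau\Big(\tau L+\frac\eps\tau\Big)\int_{t+\tau}^{t+2\tau}\big(1+\|\nabla u\|_{L^2}^2\big)\,ds+\frac{C}{\tau L}\,m([t+\tau,t+2\tau]).
\]
By \eqref{eq:bounds}, $\int_0^Te\,dt\le C(\tau L+\eps/\tau+1/L)\le C\eps^\eta$.

For the last assertion, take $t=0$ and $k(s)=\theta(s/\eps)\int_s^\infty\kappa\,d\sigma$ in \eqref{eq:EL}, where $\theta$ is smooth, vanishes on $[0,3/2]$, and equals $1$ on $[2,\infty)$. The functions $k$, $\eps k'$, and $\tilde k$ are uniformly bounded and supported in $(\eps,2\tau)$. By \eqref{eq:bounds}, all terms in \eqref{eq:EL} other than the inertial one tend to zero. Hence so does the inertial term. For $s\ge2\eps$ we have $\tilde k(s)=\int_s^\infty\tilde\kappa\,d\sigma$, while
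\[
 \int_0^\infty\Big(\int_s^\infty\tilde\kappa\,d\sigma\Big)\ddot\varphi(s)\,ds=\hat u(0)-u_0^\eps .
\]
The interval $(0,2\eps)$ is negligible by \eqref{eq:layer}. Thus $\int_\Omega\rho_0^\eps(\hat u(0)-u_0^\eps)\cdot\zeta\,dx\to0$.
\end{proof}

Estimate \eqref{eq:avg} admits only Lipschitz test functions, and those produced by singular integrals are not Lipschitz. We remedy this by truncating the pressure. Set
\begin{equation}\label{eq:res}
\begin{gathered}
 \hat p=\min\{p,\eps^{-4}\},\qquad\Sigma=\hat S-\hat pI,\\
 \cR=\partial_t(\rho\hat u)+\div(\rho\hat u\otimes u)-\div\Sigma .
\end{gathered}
\end{equation}

\begin{proposition}[Dual estimate]\label{prop:dual}
There is $q_0\in(4,\infty)$, depending only on $\alpha$, such that $\chi\cR\to0$ in $L^1(0,T;W^{1,q_0}(\T)')$ for every $\chi\in C_c^\infty(\Omega)$.
\end{proposition}

\begin{proof}
We use two facts. First, suppose that $z\in L^1(Q)$ satisfies, for a.e.\ $t$,
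\begin{equation}\label{eq:z}
 \Big|\int_\T z(t)f\,dx\Big|\le h(t)\,\|\nabla^2\Delta^{-1}f\|_{L^\infty}\qquad\forall f\in C^\infty(\T).
\end{equation}
By the Hahn-Banach theorem, $z(t)=\sum R_{ij}\sigma_{ij}$ for measures $\sigma_{ij}$ of mass at most $Ch(t)$. Mollification and the weak-type estimate give $\|z(t)\|_{L^{1,\infty}}\le Ch(t)$. Integrating the measures of the superlevel sets in time, we find
\begin{equation}\label{eq:weaktype}
 \|z\|_{L^{1,\infty}(Q)}\le C\|h\|_{L^1(0,T)} .
\end{equation}
Second, for $0<\vartheta<1$ and $1/s=1-\vartheta/4$,
\begin{equation}\label{eq:interp}
 \|z\|_{L^s(Q)}\le C\|z\|_{L^{1,\infty}(Q)}^{1-\vartheta}\|z\|_{L^{4/3}(Q)}^\vartheta .
\end{equation}

{\it Step 1: The truncated part of the pressure is small.} Let $0\le\chi\in C_c^\infty(\Omega)$ and insert $\zeta=\chi\nabla\Delta^{-1}f$ into \eqref{eq:avg}. We have
\[
 \div\zeta=\chi f-\chi(f)_\T+\nabla\chi\cdot\nabla\Delta^{-1}f,
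\]
and $\nabla\Delta^{-1}$ maps $L^4$ into $W^{1,4}\subset L^\infty$. Hence the integral in \eqref{eq:avg} has the form $\int_\T(g-\chi p)f\,dx$, with
\[
 \|g(t)\|_{L^{4/3}}\le C\big(\|\rho\hat a\|_{L^1}+\|\hat S\|_{L^2}+\|p\|_{L^1}\big)(t),\qquad\|g\|_{L^{4/3}(Q)}\le C\eps^{-1/2}.
\]
The function $z=\chi p-g$ satisfies \eqref{eq:z} with $h=Ce$. In particular it has zero mean. Since $p\ge0$, its negative part is bounded by $|g|$. By \eqref{eq:weaktype} and \eqref{eq:interp} with small $\vartheta$,
\[
 \|z\|_{L^1(Q)}=2\|z_-\|_{L^1(Q)}\le C\eps^{\eta/2}.
\]
The set $\{p>\eps^{-4}\}\subset Q$ has measure at most $C\eps^4$. Therefore
\begin{equation}\label{eq:tail}
 \int_Q\chi(p-\hat p)\le\|z\|_{L^1(Q)}+C\eps\|g\|_{L^{4/3}(Q)}\le C\eps^{\eta/2}.
\end{equation}

{\it Step 2: Conclusion.} Let $\chi\in C_c^\infty(\Omega)$. We combine \eqref{eq:hatmom}, \eqref{eq:avg}, and \eqref{eq:tail}, the latter with a larger cutoff. This gives
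\[
 |\langle\chi\cR(t),\zeta\rangle|\le h(t)\|\zeta\|_{W^{1,\infty}}\quad\forall\zeta\in C^\infty(\T;\R^d),\qquad\|h\|_{L^1(0,T)}\le C\eps^{\eta/2}.
\]
Define $Y_{ij}$ by $\int_\T Y_{ij}(t)f\,dx=\langle\chi\cR_i(t),\partial_j\Delta^{-1}f\rangle$. Then $\|Y\|_{L^{1,\infty}(Q)}\le C\eps^{\eta/2}$ by \eqref{eq:weaktype}. Since $\cR=\rho\hat a-\div\Sigma$ and $\hat p\le\eps^{-4}$, we also have $\|Y\|_{L^{4/3}(Q)}\le C\eps^{-4}$. By \eqref{eq:interp}, $Y\to0$ in $L^s(Q)$ for some $s\in(1,4/3)$ depending only on $\eta$. Finally,
\[
 \langle\chi\cR,\zeta\rangle=\int_\T Y:\nabla\zeta\,dx+\langle\chi\cR,(\zeta)_\T\rangle,
\]
and the assertion follows with $q_0=s/(s-1)$.
\end{proof}

%--------------------------------------------------------------------------
\section{Oscillations of the stress}\label{sec:flux}
%--------------------------------------------------------------------------

Let $\eps_n\to0$ and index the fields of the corresponding minimizers by $n$. We write $D_n=D_{u_n}$. Since $\gamma>d/2$, we may increase $q_0$ so that $1/q_0<1/d-1/(2\gamma)$. For $q\ge q_0$, the conjugate exponent $\beta'$ then satisfies
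\begin{equation}\label{eq:emb}
 W^{1,q_*}(\T)\subset L^{\beta'}(\T)\ \text{compactly},\qquad\|vf\|_{L^{\beta'}}\le C\|v\|_{H^1}\|f\|_{L^q}.
\end{equation}

We first extract a subsequence, the same for all $T$. By \eqref{eq:bounds} and the continuity equation, we may assume that $u_n\weakly u$ in $L^2(0,\infty;H^1_0(\Omega))$ and $\rho_n\to\rho$ in $C_{\rm w}([0,T];L^\gamma)$. The latter implies convergence in $C([0,T];H^{-1})$, so $\rho_nu_n\weakly\rho u$.

By \eqref{eq:hatbounds}, $\rho_n\hat u_n$ is bounded in $L^\infty_tL^\beta_x$ and also converges weakly to $\rho u$. For $\zeta\in C_c^\infty(\Omega;\R^d)$, the time derivative of $\int_\Omega\rho_n\hat u_n\cdot\zeta\,dx$ is the sum of a term bounded in $L^2(0,T)$ and a term tending to zero in $L^1(0,T)$, by Proposition \ref{prop:dual}. This and \eqref{eq:emb} give, for $q\ge q_0$,
\begin{equation}\label{eq:conv}
\begin{split}
 \rho_n\hat u_n&\to\rho u\quad\text{in }C_{\rm w}([0,T];L^\beta)\ \text{and in }C([0,T];(W^{1,q_*})'),\\
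 \rho_n\hat u_n\otimes u_n&\weakly\rho u\otimes u\quad\text{in }L^2(0,T;L^{q'}).
\end{split}
\end{equation}
By Proposition \ref{prop:avg}, $(\rho u)(0)=\rho_0u_0$.

We may also assume that $\rho_n$ generates a Young measure $\nu=\nu_{t,x}$. Its barycenter is $\rho$. For a function $b$ of the density variable $r$ we write
\[
 \ov b=\int b\,d\nu,\qquad\Var(b)=\frac12\iint|b(r)-b(r')|^2\,d\nu(r)\,d\nu(r').
\]

To avoid further extractions, we fix a free ultrafilter $\cU$ on $\mathbb N$. All remaining limits in $n$, strong or weak, are taken along $\cU$. Let $\cH$ be the Hilbert space obtained from the bounded sequences in $L^2(Q)$, with the product
\[
 (f,g)_\cH=\lim_\cU\int_Qf_ng_n,
\]
by factoring out null sequences and completing. We identify $L^2(Q)$ with the subspace of constant sequences. The orthogonal projection $f\mapsto\ov f$ onto this subspace maps a sequence to its weak limit. Uniformly bounded sequences of operators on $L^2(Q)$ act on $\cH$. Vectors and tensors are treated componentwise.

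\begin{definition}[Slow sequences]
For $q_0\le q<\infty$, let $\cS_q$ be the space of sequences $f_n$ which are bounded in $L^\infty(0,T;L^q(\T))$ and for which $D_nf_n$ is bounded in $L^2(0,T;L^{q_*}(\T))$. We set $\cS_\infty=\bigcap_q\cS_q$. We denote by $\cS$ the closure of $\cS_\infty$ in $\cH$ and by $P$ the orthogonal projection onto $\cS$.
\end{definition}

\begin{lemma}[The slow projection]\label{lem:slow}
Consider the operators $R_{ij}$, multiplication by $\phi\in C^\infty(\ov Q)$, and multiplication by $b(\rho_n)$, where $b$ is Lipschitz and $|b|+r|b'|$ is bounded. Each of them preserves $\cS_q$ and commutes with $P$. Moreover, $L^2(Q)\subset\cS$ and
\begin{equation}\label{eq:P}
 P(u_n-u)=0,\qquad P\hat S_n=\A(\rho_n)P\nabla u_n .
\end{equation}
\end{lemma}

\begin{proof}
Both $D_n\phi$ and $D_nb(\rho_n)=-\rho_nb'(\rho_n)\div u_n$ are bounded in $L^2(Q)$. Hence the multiplications preserve $\cS_q$, by the product rule. For $R=R_{ij}$ we have
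\[
 D_nRf_n=R(D_nf_n+f_n\div u_n)-(Rf_n)\div u_n+\div\big(u_nRf_n-R(u_nf_n)\big),
\]
so $R$ preserves $\cS_q$ by \eqref{eq:comm}. All these operators are bounded and self-adjoint on $\cH$ and leave $\cS$ invariant. Therefore they commute with $P$. Since $1\in\cS_\infty$, the space $\cS$ contains all smooth functions, and thus $L^2(Q)$.

Let $f\in\cS_\infty$. Then $\partial_tf_n$ is bounded in $L^2(0,T;W^{-1,q_*})$, so $f_n$ is relatively compact in $C([0,T];H^{-1})$. Consequently $(f,u_n-u)_\cH=0$, which is the first identity.

For the second one, it suffices to show $(f,\hat S_n-S_n)_\cH=0$. By multiplying with cutoffs, we may assume that the $f_n$ vanish outside a fixed compact subinterval of $(0,T)$. A change of variables gives
\begin{gather*}
 \int_Q\hat S_nf_n=\int\kappa(\sigma)\Big(\int_QS_nf_n^\sigma\Big)d\sigma,\\
 f_n^\sigma(s)=\big(f_n(s-\sigma)\circ X_{s,s-\sigma}\big)\det\nabla X_{s,s-\sigma}.
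\end{gather*}
For $\sigma\le2\tau$, the functions $f_n^\sigma$ are bounded in $L^4(Q)$ by \eqref{eq:short}. Integration along particle paths yields
\[
 \|f_n^\sigma-f_n\|_{L^1(Q)}\le C\tau\|D_nf_n\|_{L^1(Q)}+C\tau L\|f_n\|_{L^1(Q)}\to0 .
\]
Hence $f_n^\sigma-f_n\to0$ in $L^2(Q)$, uniformly in $\sigma$, and the claim follows.
\end{proof}

Let $\Pi F=\nabla\Delta^{-1}\div F$ be the orthogonal projection of tensor fields onto gradients. It is composed of the operators $R_{ij}$, so Lemma \ref{lem:slow} applies to it.

\begin{proposition}[Flux identity]\label{prop:flux}
The sequence $\hat p_n$ is bounded in $L^{1+1/q_0}_{\rm loc}((0,T)\times\Omega)$. The weak limit $\ov\Sigma$ of $\Sigma_n$ satisfies
\begin{equation}\label{eq:limit}
 \partial_t(\rho u)+\div(\rho u\otimes u)=\div\ov\Sigma\qquad\text{in }(0,T)\times\Omega .
\end{equation}
For all tensor-valued $F\in\cS_\infty$ and all $\phi\in C_c^\infty((0,T)\times\Omega)$,
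\begin{equation}\label{eq:flux}
 \lim_\cU\int_Q\phi\,\Sigma_n:\Pi(F_n-\ov F)=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $F\in\cS_q$ with $q\ge q_0$, and put $\zeta_n=\Delta^{-1}\div F_n$. Then $\nabla\zeta_n=\Pi F_n$ belongs to $\cS_q$. From
\[
 \nabla D_n\zeta_n=D_n\nabla\zeta_n+\nabla\zeta_n\nabla u_n,\qquad(D_n\zeta_n)_\T=(u_n\cdot\nabla\zeta_n)_\T
\]
we see that $D_n\zeta_n$ is bounded in $L^2(0,T;W^{1,q_*})$. By \eqref{eq:emb}, $\zeta_n$ is bounded in
\begin{equation}\label{eq:testspace}
 L^\infty(0,T;W^{1,q})\cap H^1(0,T;L^{\beta'}),
\end{equation}
and hence relatively compact in $C(\ov Q)$. By mollification, $\phi\zeta_n$ is an admissible test function in \eqref{eq:res}. Proposition \ref{prop:dual} gives
\begin{equation}\label{eq:tested}
 \int_Q\phi\,\Sigma_n:\nabla\zeta_n=\int_Q\phi\,\rho_n\hat u_n\cdot D_n\zeta_n+\int_Q\big(\rho_n\hat u_nD_n\phi-\Sigma_n\nabla\phi\big)\cdot\zeta_n+o(1).
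\end{equation}
The right-hand side is bounded, since $\Sigma_n$ is bounded in $L^1(Q)$.

First take $F_n=f_nI$ with $f_n=(1+\rho_n)^{\gamma/q_0}$. This sequence lies in $\cS_{q_0}$, because $|D_nf_n|\le Cf_n|\div u_n|$. As $\div\zeta_n=f_n-(f_n)_\T$, we find that $\int_Q\phi\,\hat p_nf_n$ is bounded. Since $f_n\ge\hat p_n^{1/q_0}$, this is the pressure bound. Equation \eqref{eq:limit} now follows from \eqref{eq:conv} and Proposition \ref{prop:dual}.

Next let $F\in\cS_\infty$. Then $\zeta_n\to\zeta=\Delta^{-1}\div\ov F$ uniformly. Hence $D_n\zeta_n\to D_u\zeta$ in distributions, and so weakly in $L^2(0,T;W^{1,q_*})$. By \eqref{eq:conv}, the right-hand side of \eqref{eq:tested} converges to
\[
 \int_Q\phi\,\rho u\cdot D_u\zeta+\int_Q\big(\rho uD_u\phi-\ov\Sigma\nabla\phi\big)\cdot\zeta .
\]
The field $\zeta$ belongs to \eqref{eq:testspace} for all $q$, so we can test \eqref{eq:limit} with $\phi\zeta$. This shows that the last expression equals $\int_Q\phi\,\ov\Sigma:\Pi\ov F$, and \eqref{eq:flux} follows.
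\end{proof}

To state the consequence of \eqref{eq:flux} that we need, we localize the product of $\cS$. For $f,g\in\cS_\infty$, the weak limit $\ov{fg}$ of $f_ng_n$ satisfies $\|\ov{fg}\|_{L^1}\le\|f\|_\cH\|g\|_\cH$. Thus $(f,g)\mapsto\ov{fg}$ extends to a continuous, symmetric, nonnegative bilinear map $\cS\times\cS\to L^1(Q)$. It is characterized by
\[
 \int_Q\phi\,\ov{fg}=(\phi f,g)_\cH\qquad\forall\phi\in C^\infty(\ov Q).
\]
It obeys the Cauchy-Schwarz inequality a.e.\ in $Q$, and $\ov{fg}=f\,\ov g$ if $f\in L^2(Q)$.

The slow part of the oscillation of the velocity gradient is
\[
 w:=P\nabla u_n-\nabla u\in\cS .
\]
It satisfies $\ov w=0$. We also put $p^k_n=(\rho_n\wedge k)^\gamma$, so that $p^k\in\cS_\infty$.

\begin{proposition}[Oscillation estimate]\label{prop:osc}
The function $V=\Var(r^\gamma)$ belongs to $L^1(Q)$. As $k\to\infty$, the elements $p^k-\ov{p^k}$ converge in $\cH$ to some $\pi\in\cS$, and a.e.\ in $(0,T)\times\Omega$
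\begin{equation}\label{eq:osc}
 \ov{\pi\tr w}\ge\frac{\mu_0}2\,\ov{|w|^2}-C|\nabla u|^2\int|\A(r)-\A(\rho)|^2\,d\nu(r).
\end{equation}
\end{proposition}

\begin{proof}
Let $\pi^k=p^k-\ov{p^k}$, so that $\|\pi^k\|_\cH^2=\int_Q\Var((r\wedge k)^\gamma)$. We apply \eqref{eq:flux} with $F=p^kI$ and $0\le\phi\le1$. We have $\tr\Pi(\pi_n^kI)=\pi_n^k-(\pi_n^k)_\T$. The means tend to zero uniformly in time, since $(p_n^k)_\T$ is bounded in $H^1(0,T)$. Therefore
\[
 \lim_\cU\int_Q\phi\,\hat p_n\pi_n^k=\big(\phi\hat S_n,\Pi(\pi^kI)\big)_\cH\le C\|\pi^k\|_\cH,
\]
with $C$ independent of $\phi$ and $k$. The sequence $\hat p_n$ is locally equi-integrable and agrees with $\rho_n^\gamma$ outside sets of vanishing measure. Hence the left-hand side equals
\[
 \int_Q\frac\phi2\iint(r^\gamma-r'^\gamma)\big((r\wedge k)^\gamma-(r'\wedge k)^\gamma\big)\,d\nu(r)\,d\nu(r')\ge\int_Q\phi\Var((r\wedge k)^\gamma).
\]
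Letting $\phi$ increase to the indicator of $(0,T)\times\Omega$, we obtain $\|\pi^k\|_\cH\le C$. Thus $V\in L^1(Q)$ by monotone convergence. By dominated convergence,
\[
 \|\pi^k-\pi^l\|_\cH^2=\int_Q\Var\big((r\wedge k)^\gamma-(r\wedge l)^\gamma\big)\to0\qquad\text{as }k,l\to\infty,
\]
and so $\pi$ exists.

By Proposition \ref{prop:flux}, the norm of $\hat p_n-p_n^k$ in $L^{1+1/(2q_0)}(\operatorname{supp}\phi)$ tends to zero as $n\to\infty$ and then $k\to\infty$. For $F\in\cS_\infty$, the sequence $\Pi(F_n-\ov F)$ is bounded in every $L^q(Q)$, has weak limit zero, and belongs to $\cS$. Thus \eqref{eq:flux} can be written as
\[
 \big(\phi(P\hat S_n-\pi I),\Pi(F-\ov F)\big)_\cH=0 .
\]
By continuity, this identity holds for all $F\in\cS$.

For $\psi\in C^\infty(\ov Q)$, Lemma \ref{lem:slow} and the first identity in \eqref{eq:P} give $\psi w=P\nabla(\psi(u_n-u))$. Since $\Pi$ commutes with $P$,
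\begin{equation}\label{eq:grad}
 \Pi(\psi w)=\psi w .
\end{equation}
In particular $\Pi w=w$. We choose $F=w$ and use the second identity in \eqref{eq:P} to get
\begin{equation}\label{eq:divcurl}
 \ov{\pi\tr w}=\ov{\A(\rho_n)w:w}+\ov{(\A(\rho_n)-\A(\rho))\nabla u:w}\qquad\text{a.e.\ in }(0,T)\times\Omega .
\end{equation}
The term $\A(\rho)\nabla u$ could be subtracted because $\ov w=0$.

Inequality \eqref{eq:korn} carries over to the range of $\Pi$ in $\cH$. By \eqref{eq:grad}, we have $(\A(\rho_n)\psi w,\psi w)_\cH\ge\mu_0\|\psi w\|_\cH^2$ for all $\psi$. So the first term on the right of \eqref{eq:divcurl} is at least $\mu_0\ov{|w|^2}$. The Cauchy-Schwarz and Young inequalities, applied to the second term, give \eqref{eq:osc}.
\end{proof}

%--------------------------------------------------------------------------
\section{Convergence}\label{sec:conv}
%--------------------------------------------------------------------------

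We now prove Theorem \ref{thm:main}. The main task is to show that $\nu$ is a Dirac mass. For $t\in(-1,0)$ we set $\rho_n=\rho_0^{\eps_n}$ and $u_n=0$. Accordingly, $\nu=\delta_{\rho_0}$ and $u=0$ for $t<0$, and all terms containing $w$ are extended by zero. The transport equations below hold in $(-1,T)\times\T$, so they include the initial conditions.

Since $|r-r'|^\gamma\le|r^\gamma-r'^\gamma|$, Jensen's inequality gives
\begin{equation}\label{eq:moment}
 \int|r-\rho|^{2\gamma}\,d\nu\le2V\in L^1 .
\end{equation}

\medskip
{\it Step 1: Renormalization.} Let $b\in C^1([0,\infty))$ be constant for large $r$, with $b^\sharp$ Lipschitz. Equation \eqref{eq:ren} holds for $(\rho_n,u_n)$, and the sequences $b(\rho_n)$ and $b^\sharp(\rho_n)$ are slow. By \eqref{eq:P} and the definition of $w$, the limit of this equation is
\begin{equation}\label{eq:bbar}
 D_u\ov b=-\ov{rb'}\,\div u-\ov{b^\sharp(\rho_n)\tr w}.
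\end{equation}

We deduce \eqref{eq:ren} for $(\rho,u)$ by the argument of Feireisl \cite{Fe01}. Let $B$ be smooth and concave, with $B(r)=r$ on $[0,1]$ and $B$ constant on $[3,\infty)$. Put $B_k=kB(\cdot/k)$. For any $b$ as in \eqref{eq:ren}, equations \eqref{eq:chain} and \eqref{eq:bbar} give
\[
 D_ub(\ov{B_k})=-b'(\ov{B_k})\,\ov{rB_k'}\,\div u-b'(\ov{B_k})\,\ov{B_k^\sharp(\rho_n)\tr w}.
\]
We have $0\le\ov{rB_k'}\le\ov{B_k}$, and both functions tend to $\rho$ a.e. So the first term on the right tends to $-\rho b'(\rho)\div u$ by dominated convergence. The second one is bounded by $C(\Var(B_k^\sharp)\,\ov{|w|^2})^{1/2}$. The functions $B_k^\sharp$ are equi-Lipschitz and vanish on $[0,k]$, so $\Var(B_k^\sharp)\to0$ in $L^1$ by \eqref{eq:moment}. Hence
\begin{equation}\label{eq:brho}
 D_ub(\rho)=-\rho b'(\rho)\div u,
\end{equation}
which is \eqref{eq:ren}.

\medskip
{\it Step 2: The defect.} For a function $f$ of $r$, write $[f]=\ov f-f(\rho)$. Set
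\[
 g(r)=\frac1{1+r},\qquad G(r)=\frac{r^\gamma}{\gamma-1}+g(r),\qquad\xi=\frac{[G]}{(1+\rho)^\gamma}.
\]
Since $G''\ge c/(1+r)$, Taylor's formula gives
\begin{equation}\label{eq:coerc}
 \int\frac{(r-\rho)^2}{1+r+\rho}\,d\nu\le C[G].
\end{equation}
We apply \eqref{eq:lip} to $\A$ and $g^\sharp$, and we use the identity
\[
 [g]=\int\frac{(r-\rho)^2}{(1+r)(1+\rho)^2}\,d\nu .
\]
With \eqref{eq:coerc}, this yields
\begin{equation}\label{eq:small}
 \int\Big(|\A(r)-\A(\rho)|^2+|g^\sharp(r)-g^\sharp(\rho)|^2\Big)d\nu+[g]\le C\,\frac{[G]}{1+\rho}.
\end{equation}
From $|G(r)-G(\rho)|\le C(1+\rho)^{\gamma-1}(1+|r-\rho|^\gamma)$ and \eqref{eq:moment} we also get
\begin{equation}\label{eq:L2}
 (1+\rho)\,\xi\le C(1+\sqrt V)\in L^2 .
\end{equation}

The source term in the equation for $\xi$ will be $(1+\rho)^{-\gamma}\Phi$, where
\[
 \Phi:=\Big(\frac{\gamma\rho}{1+\rho}[G]-[rG']\Big)\div u-\ov{\pi\tr w}-\ov{g^\sharp(\rho_n)\tr w}.
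\]
We claim that
\begin{equation}\label{eq:Phi}
 (1+\rho)\,\Phi\le C(1+|\nabla u|^2)\,[G]\qquad\text{a.e.\ in }(0,T)\times\Omega .
\end{equation}
Indeed, $rG'=\gamma G+h$ with $h=rg'-\gamma g$. Since $|h''|\le Cg''$, we have $|[h]|\le C[g]$. The coefficient of $\div u$ equals $-\gamma[G]/(1+\rho)-[h]$, so its modulus is at most $C[G]/(1+\rho)$ by \eqref{eq:small}. Since $\ov w=0$,
\[
 \big|\ov{g^\sharp(\rho_n)\tr w}\big|\le\frac{\mu_0}2\,\ov{|w|^2}+C\int|g^\sharp(r)-g^\sharp(\rho)|^2d\nu .
\]
Now \eqref{eq:Phi} follows from \eqref{eq:osc} and \eqref{eq:small}.

\medskip
{\it Step 3: The defect vanishes.} Let $G_k$ be the $C^1$ function which equals $G$ on $[0,k]$ and is affine on $[k,\infty)$. Then $G_k^\sharp=(r\wedge k)^\gamma+g^\sharp(r\wedge k)$. We subtract \eqref{eq:brho} from \eqref{eq:bbar} for $b=G_k-G'(k)r$. Linear functions of $r$ affect neither $[\,\cdot\,]$ nor $b^\sharp$. Hence $[G_k]\ge0$ is bounded and
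\[
 D_u[G_k]=-[rG_k']\div u-\ov{G_k^\sharp(\rho_n)\tr w}.
\]
By Proposition \ref{prop:osc}, as $k\to\infty$,
\[
 \ov{G_k^\sharp(\rho_n)\tr w}\to\ov{\pi\tr w}+\ov{g^\sharp(\rho_n)\tr w}\qquad\text{in }L^1 .
\]

Let $0\le\theta\le1$ be smooth, with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty)$. For $l,\delta>0$ put
\[
 \Theta(r,z)=r\,\theta(r/l)\log\Big(1+\frac{z}{\delta(1+r)^\gamma}\Big).
\]
We apply \eqref{eq:chain} to $\Theta(B_{3l}(\rho),[G_k])=\Theta(\rho,[G_k])$, using \eqref{eq:brho} for the first argument, and let $k\to\infty$. To justify this limit, note that $\Theta$ vanishes for $r\ge2l$, that $\partial_z\Theta$ is bounded, and that $\Theta$ and $\partial_r\Theta$ grow at most linearly in $z$. On $\{\rho\le2l\}$, the functions $[G_k]$ and $[rG_k']$ converge a.e.\ to $[G]$ and $[rG']$. By \eqref{eq:moment}, they are dominated there by $C_l(1+\sqrt V)\in L^2$. Hence
\[
 f:=\Theta(\rho,[G])=\rho\,\theta(\rho/l)\log(1+\xi/\delta)
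\]
satisfies
\[
 \partial_tf+\div(fu)=\frac{\rho\,\theta(\rho/l)\,\Phi}{(1+\rho)^\gamma(\delta+\xi)}-\frac{\rho^2}l\,\theta'(\rho/l)\log\Big(1+\frac\xi\delta\Big)\div u,
\]
with an integrable right-hand side.

By \eqref{eq:Phi}, the first term on the right is at most $C(1+|\nabla u|^2)$, with $C$ independent of $l$ and $\delta$. The second one is bounded by $C\delta^{-1}\rho\,\xi\,|\div u|\,\mathbf 1_{\{\rho\ge l\}}$. By \eqref{eq:L2}, it tends to zero in $L^1$ as $l\to\infty$. Since $f=0$ for $t<0$, integration and Fatou's lemma give
\[
 \int_Q\rho\log\Big(1+\frac\xi\delta\Big)\le CT\int_Q(1+|\nabla u|^2)\qquad\text{for all }\delta>0 .
\]
Letting $\delta\to0$, we conclude that $\xi=0$ a.e.\ on $\{\rho>0\}$. By \eqref{eq:coerc}, $\nu$ is a Dirac mass there. On $\{\rho=0\}$ it is the Dirac mass at $0$, since it is supported in $[0,\infty)$ and has barycenter $0$. Thus $\rho_n\to\rho$ in measure, and hence in $L^1(Q)$, along the subsequence chosen in Section \ref{sec:flux}.

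\medskip
{\it Step 4: Conclusion.} Since $\A$ is bounded and continuous, $\A(\rho_n)\nabla u_n\weakly\A(\rho)\nabla u$ in $L^2(Q)$. By \eqref{eq:P}, $\hat S_n$ has the same weak limit. The truncated pressures $\hat p_n$ converge to $\rho^\gamma$ in measure, and locally in $L^1$ by Proposition \ref{prop:flux}. Therefore
\[
 \ov\Sigma=\A(\rho)\nabla u-\rho^\gamma I,
\]
and \eqref{eq:limit} is the momentum equation in \eqref{eq:NS}. The continuity equation and the initial conditions follow from the convergences at the beginning of Section \ref{sec:flux}, and \eqref{eq:ren} was proved in Step 1.

It remains to check \eqref{eq:ei}. We multiply \eqref{eq:energy} by a nonnegative test function of time and integrate. The kinetic and internal energies are convex in $(\rho,\rho u)$, and so weakly lower semicontinuous. For the dissipation we use $\Gamma\ge2\Psi$ and
\[
 \A(\rho_n)^{1/2}\nabla u_n\weakly\A(\rho)^{1/2}\nabla u\qquad\text{in }L^2(Q).
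\]
This gives \eqref{eq:ei} for a.e.\ $t\in(0,T)$. As $T$ is arbitrary, Theorem \ref{thm:main} is proved. \qed

\end{document}
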